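\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\title[Integral Hodge classes and real multiplication]{Abelian varieties with real multiplication and the integral Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Homology}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\pp}{\mathfrak{p}}

\newtheorem{thm}{Theorem}[section]
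\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{abstract}
We show that the integral Hodge conjecture for abelian varieties with real multiplication depends on how the prime $2$ decomposes in the field of endomorphisms. In particular, a very general principally polarized abelian fourfold with multiplication by the integers of a real quadratic field satisfies the conjecture if and only if the discriminant is congruent to $1$ modulo $8$.
\end{abstract}

\maketitle

\section*{Introduction}

We determine the families of principally polarized complex abelian varieties with real multiplication by a maximal order, of relative dimension at least two, on which an odd multiple of the minimal curve class is algebraic. For a large class of fields this decides the integral Hodge conjecture for one-cycles on the very general member, in every relative dimension.

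Let $F$ be a totally real field of degree $d$, with ring of integers $\OO$. Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g=nd$ with real multiplication by $\OO$, in the sense of Section \ref{RM_preliminary}. We call $n$ the relative dimension. The \emph{minimal class} is the integral Hodge class
\[
\gamma=\frac{\theta^{g-1}}{(g-1)!}\in\Homology^{2g-2}(A,\Z)=\Homology_2(A,\Z).
\]
An integral class is \emph{algebraic} if it is the class of a cycle with integer coefficients. The main theorem is the following.

\begin{thm}\label{thm:main}
Suppose that $n\geq 2$ and $g\geq 4$.
\begin{enumerate}
\item If $n=2$ and $2$ splits completely in $F$, then an odd multiple of $\gamma$ is algebraic on every $A$.
\item In all other cases, no odd multiple of $\gamma$ is algebraic on a very general $A$.
\end{enumerate}
\end{thm}

The first part is an instance of a construction that works at any prime and also for $n=1$. Write $e(\pp)$ and $f(\pp)$ for the ramification index and the residue degree of a prime $\pp\subset\OO$. We say that a prime number $\ell$ is \emph{mild} for $(F,n)$ if every $\pp$ above $\ell$ satisfies
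\[
n\,e(\pp)<\ell,\qquad\text{or}\qquad n\,e(\pp)=\ell\ \text{ and }\ f(\pp)=1.
\]

\begin{thm}\label{thm:mild}
If $\ell$ is mild for $(F,n)$, then on every $A$ the class $m\gamma$ is algebraic for some integer $m$ prime to $\ell$. If all primes are mild, then every $A$ satisfies the integral Hodge conjecture for one-cycles.
\end{thm}

Together, the two theorems give complete answers in the following situations.

\begin{cor}\label{cor:fourfolds}
Let $F$ be a real quadratic field of discriminant $D$. A very general principally polarized abelian fourfold with real multiplication by $\OO$ satisfies the integral Hodge conjecture, in all degrees, if and only if $D\equiv 1 \pmod 8$.
\end{cor}

\begin{cor}\label{cor:squarefree}
Suppose that the discriminant of $F$ is squarefree and prime to $3$. A very general $A$ satisfies the integral Hodge conjecture for one-cycles if and only if $n=1$, or $n=2$ and $2$ splits completely in $F$, or $g=3$.
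\end{cor}

We do not decide what happens at odd primes that are not mild, nor at the prime $2$ when $n=1$ and $2$ is not mild.

The integral Hodge conjecture holds for abelian threefolds by Grabowski \cite{Gra}. Beckmann and de Gaay Fortman \cite{BF} reduced its one-cycle case, for a principally polarized abelian variety, to the algebraicity of $\gamma$. They deduced it for products of Jacobians and for a dense set of varieties isogenous to such products. The first counterexamples are due to Engel, de Gaay Fortman and Schreieder \cite{EFS}, who proved the case $F=\Q$ of Theorem \ref{thm:main} by means of matroidal degenerations. Stronger divisibility results for $F=\Q$ were then obtained by Engel and Schreieder \cite{ES}. The essential new cases of Theorem \ref{thm:main} are $n=2$ and $n=3$, where the conjecture is true for $F=\Q$ and the answer is changed by the field.

Our obstruction does not use matroids. It is read off from the harmonic volume of B.~Harris \cite{Har}, which we show to be rigid in families. Rigidity of Abel--Jacobi invariants on very general abelian varieties goes back to Nori (see \cite[Section 14]{Hai}), and Keast and Kerr \cite{KK} studied it over other locally symmetric varieties by infinitesimal methods. Here a local computation is combined with Moore's ergodicity theorem. We then evaluate the invariant near the cusps; for earlier uses of special or degenerate fibers to constrain Abel--Jacobi invariants, see \cite{BE,Zha}. The cycles in Theorem \ref{thm:mild} are built from divisors and from Chern classes of Mukai's semi-homogeneous bundles \cite{Muk}.

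The first section fixes notation and collects the facts we need on real multiplication and harmonic volumes. In the second section we construct cycles and prove Theorem \ref{thm:mild}. The third contains the obstruction and the proof of Theorem \ref{thm:main}, and the fourth contains the proofs of the corollaries.

\section{Preliminaries}

All varieties are defined over $\C$.

\subsection{Abelian varieties with real multiplication and their lattices}\label{RM_preliminary}
A \emph{real multiplication} by $\OO$ on $(A,\theta)$ is a unital ring homomorphism $\OO\to\End(A)$ whose image is fixed pointwise by the Rosati involution. Let $\OO^\vee\subset F$ be the dual of $\OO$ for the trace form, and set $M=\Homology^1(A,\Z)$. The pairing $(u,v)\mapsto\langle u\wedge v,\gamma\rangle$ on $M$ is unimodular, and there is a unique $\OO$-bilinear alternating form $\psi\colon M\times M\to\OO^\vee$ with
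\begin{equation}\label{eq:gamma}
\langle u\wedge v,\gamma\rangle=\Tr\psi(u,v).
\end{equation}
By the classification of alternating forms over a Dedekind domain \cite{Shi}, we can write
\begin{equation}\label{eq:lattice}
M=\bigoplus_{i=1}^n\OO p_i\oplus\bigoplus_{i=1}^n\OO^\vee q_i,\qquad
\psi(p_i,q_j)=\delta_{ij},\quad\psi(p_i,p_j)=\psi(q_i,q_j)=0.
\end{equation}
The polarization identifies $\Homology_1(A,\Z)$ with $M$ as an $\OO$-module, and the Riemann form $E$ with $\pm\Tr\psi$. For $a\in F$, the alternating form $E(a\,\cdot,\cdot)$ defines a rational class $\theta_a$ of type $(1,1)$. It is the class of a divisor when $a\in\OO$.

Fix the lattice \eqref{eq:lattice}, the class $\theta\in\bigwedge^2M$ and the real torus $T=\Hom(M,\R/\Z)$. The group $G\cong\Sp_{2n}(\R)^d$ of $F$-linear automorphisms of $M_\R$ preserving $\theta$ acts transitively on the space $\DD$ of $F$-linear complex structures for which $\theta$ is a polarization. The space $\DD$ is a product of $d$ Siegel spaces. For $\tau\in\DD$ we write $A_\tau$ for the torus $T$ with this complex structure.

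Let $\Gamma\subset\Sp(M,\psi)$ be the principal congruence subgroup of level $3$. The quotient $S=\Gamma\backslash\DD$ is a smooth irreducible quasi-projective variety. It carries a projective abelian scheme $\mathcal{A}\to S$, and every $(A,\theta)$ as above occurs as a fiber. \emph{Very general} means outside a countable union of proper closed subvarieties of $S$. The pullback of $\mathcal{A}$ to $\DD$ is $T\times\DD$ as a smooth manifold, and the sections $\{t\}\times\DD$ are holomorphic.

The group $\Gamma$ is commensurable with $\Sp_{2n}(\OO)$, so it is an irreducible lattice in $G$. Hence the following applies to it.

\begin{prop}[Moore, {\cite[Theorem 2.2.6]{Zim}}]\label{moore}
Every closed noncompact subgroup of $G$ acts ergodically on $\Gamma\backslash G$.
\end{prop}

\subsection{The minimal class}
We use the following part of a theorem of Beckmann and de Gaay Fortman.

\begin{prop}[{\cite[Theorem 1.1]{BF}}]\label{BF}
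For a principally polarized abelian variety $(A,\theta)$, the following are equivalent:
\begin{enumerate}
\item the class $\gamma$ is algebraic;
\item the integral Hodge conjecture for one-cycles holds on $A$;
\item for every algebraic class $\alpha$ of positive degree and every $k\geq1$, the class $\alpha^k/k!$ is algebraic.
\end{enumerate}
\end{prop}

\subsection{Harmonic volumes}
A \emph{differential character} of degree $k$ on a manifold is a homomorphism $h$ from smooth $(k-1)$-cycles to $\R/\Z$ for which there is a $k$-form $\omega$, the curvature of $h$, with $h(\partial B)=\int_B\omega$ modulo $\Z$ for all smooth $k$-chains $B$. By \cite[Section 1]{CS}, differential characters form a graded commutative ring, functorially in the manifold, and the curvature is multiplicative. The characters with zero curvature are the classes in $\Homology^{k-1}(-,\R/\Z)$. The product of such a class with any character $h$ is, up to sign, its cup product with the integral characteristic class of $h$.

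An element $u\in M$ is a smooth map $T\to\R/\Z$, and hence a character of degree $1$. Its curvature is the constant $1$-form on $T$ with class $u$. From now on we identify $\bigwedge^kM_\C$ with the space of constant $k$-forms on $T$. For a smooth $2$-cycle $Z$ on $T$, the \emph{harmonic volume} is the map
\[
I_Z\colon M\times M\times M\to\R/\Z,\qquad I_Z(u,v,w)=(u*v*w)(Z),
\]
where $*$ is the product of characters.

\begin{lem}\label{volume}
The map $I_Z$ is trilinear, it changes sign when two arguments are exchanged, and
\[
I_Z(u,u,w)=\tfrac12\langle u\wedge w,[Z]\rangle \pmod\Z.
\]
\end{lem}
\begin{proof}
Only the formula needs a proof. Let $t_1,t_2$ be the coordinates of $(\R/\Z)^2$. The character $t_1*t_2$ vanishes on the two coordinate circles. Together with the diagonal circle they bound a triangle of area $\frac12$, so $t_1*t_2$ takes the value $\frac12$ on the diagonal. Therefore the square of the identity map of $\R/\Z$ is the class $\frac12\in\Homology^1(\R/\Z,\R/\Z)$. By pullback, $u*u$ is the class $\frac12u\in\Homology^1(T,\R/\Z)$. It remains to multiply by $w$.
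\end{proof}

The \emph{area} of a smooth $2$-cycle $\sum n_j\Sigma_j$ in a Riemannian manifold is $\sum|n_j|\operatorname{area}(\Sigma_j)$, where each parametrized surface $\Sigma_j$ is measured with its multiplicities.

\begin{lem}\label{small_area}
There is an absolute constant $c$ with the following property. If the image of $Z$ under $(u,v,w)\colon T\to(\R/\Z)^3$ has area $\alpha<1$, then the distance from $I_Z(u,v,w)$ to $0$ in $\R/\Z$ is at most $c\alpha$.
\end{lem}
\begin{proof}
Let $Z'$ be the image cycle. The integrals of the forms $dt_i\wedge dt_j$ over $Z'$ are integers of absolute value at most $\alpha$, so they vanish and $Z'=\partial B$ for a smooth $3$-chain $B$. As a current, $B$ is given by an integrable function $\mu\colon(\R/\Z)^3\to\Z$, its multiplicity function. By functoriality, $I_Z(u,v,w)$ is the class modulo $\Z$ of the mean value
\[
\bar\mu=\int_Bdt_1\wedge dt_2\wedge dt_3.
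\]
The total variation of $\mu$ is the mass of the current $\partial B$, which is at most $\alpha$. The Poincar\'e inequality for functions of bounded variation gives $\int|\mu-\bar\mu|\leq c\alpha$. Since $\mu$ takes integer values, the integrand is everywhere at least the distance from $\bar\mu$ to $\Z$.
\end{proof}

\section{Algebraic minimal classes}\label{sec:positive}

Let $A$ be any member of our family and fix a prime $\ell$. Denote by $\Alg\subset\Homology^*(A,\Z_\ell)$ the $\Z_\ell$-span of the algebraic classes. It is a subring, and an integral class lies in $\Alg$ if and only if some multiple of it by an integer prime to $\ell$ is algebraic.

The decomposition $\OO\otimes\Z_\ell=\prod_{\pp\mid\ell}\OO_\pp$ gives $M\otimes\Z_\ell=\bigoplus M_\pp$. Extending $a\mapsto\theta_a$ linearly and applying it to the idempotents, we get $\theta=\sum\theta_\pp$ with $\theta_\pp\in\Alg\cap\bigwedge^2M_\pp$. The next lemma provides the one division by $\ell$ that we need.

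\begin{lem}\label{bundle}
If $n\,e(\pp)=\ell$ and $f(\pp)=1$, then $\theta_\pp^\ell/\ell!\in\Alg$.
\end{lem}
\begin{proof}
Choose $a\in\pp^{-1}\smallsetminus\OO$. In the notation \eqref{eq:lattice}, the form $E(a\,\cdot,\cdot)$ is integral on the sublattice
\[
\bigoplus\pp\,p_i\oplus\bigoplus\OO^\vee q_i\subset\Homology_1(A,\Z),
\]
which has index $\rho=\ell^n$. This sublattice defines an isogeny $\pi\colon A'\to A$ of degree $\rho$, and there is a line bundle $\mathcal{L}$ on $A'$ with $c_1(\mathcal{L})=\pi^*\theta_a$. Put $\mathcal{V}=\pi_*\mathcal{L}$. The bundle $\pi^*\mathcal{V}$ is a sum of $\rho$ translates of $\mathcal{L}$, so
\[
c_k(\mathcal{V})=\binom{\rho}{k}\theta_a^k .
\]
In particular, these classes belong to $\Alg$.

Write $\theta_a=\eta+\eta'$, where $\eta\in\bigwedge^2M_\pp\otimes\Q_\ell$ and $\eta'$ is the sum of the components at the other primes above $\ell$. Since $a$ is integral at those primes, $\eta'\in\Alg$. Consequently
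\[
\binom{\rho}{\ell}\eta^\ell=\sum_{k=0}^{\ell}\binom{\rho-k}{\ell-k}\,c_k(\mathcal{V})\,(-\eta')^{\ell-k}\in\Alg.
\]
The module $M_\pp$ has rank $2\ell$ over $\Z_\ell$. Comparing Pfaffians, we find $\eta^\ell=\Nm_{F_\pp/\Q_\ell}(a)^n\,\theta_\pp^\ell$. Thus the class above equals
\[
\binom{\ell^n}{\ell}\cdot\Nm_{F_\pp/\Q_\ell}(a)^n\cdot\ell!\cdot\frac{\theta_\pp^\ell}{\ell!}.
\]
The three scalar factors have $\ell$-adic valuations $n-1$, $-n$ and $1$, so their product is a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mild}]
Let $R$ be the ring of integers of a finite unramified extension of $\Q_\ell$ whose residue field contains $\OO/\pp$ for all $\pp$ above $\ell$. As $R$ is faithfully flat over $\Z_\ell$, it is enough to show that $\gamma\in\Alg\otimes R$.

The algebra $\OO_\pp\otimes R$ is a product of $f(\pp)$ local algebras, each of rank $e(\pp)$ over $R$. The primitive idempotents of $\OO\otimes R$ therefore give decompositions
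\[
M\otimes R=\bigoplus_jM_j,\qquad\theta=\sum_j\theta_j,\qquad\theta_j\in(\Alg\otimes R)\cap\bigwedge\nolimits^2M_j.
\]
Here $M_j$ has rank $2g_j$, where $g_j=n\,e(\pp)$ if the index $j$ belongs to $\pp$. Since $\theta_j^{g_j+1}=0$ and $\sum g_j=g$, the multinomial formula reads
\[
\gamma=\sum_j\frac{\theta_j^{g_j-1}}{(g_j-1)!}\prod_{k\neq j}\frac{\theta_k^{g_k}}{g_k!}.
\]
Suppose that $\ell$ is mild, so that $g_j\leq\ell$ for all $j$. Every denominator is then a unit of $R$, except for $g_k!$ when $g_k=\ell$. In that case the corresponding prime $\pp$ has residue degree $1$, so $\theta_k=\theta_\pp$ and Lemma \ref{bundle} applies. This proves the first assertion.

If all primes are mild, the ideal of integers $m$ such that $m\gamma$ is algebraic is contained in no maximal ideal. So $\gamma$ is algebraic, and Proposition \ref{BF} gives the second assertion.
\end{proof}

\section{Non-algebraic minimal classes}\label{sec:negative}

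We call a triple $(u,v,w)$ of elements of $M$ \emph{isotropic} if $\psi$ vanishes on every pair of them. The plan is to show that, for a one-cycle that deforms over the whole moduli space, the harmonic volume vanishes on all isotropic triples. This turns out to be incompatible with Lemma \ref{volume} when the class is an odd multiple of $\gamma$.

By a \emph{family of one-cycles} we mean the following data: a nonempty Zariski open subset $S^\circ\subset S$, a finite \'etale cover $S'\to S^\circ$ of some degree $k\geq 1$, finitely many smooth projective families of curves $\mathcal{C}_j\to S'$ with $S$-morphisms $\mathcal{C}_j\to\mathcal{A}$, and integers $n_j$. The fibers of $\mathcal{C}_j$ may be disconnected. We fix such a family.

Let $\DD^\circ\subset\DD$ be the preimage of $S^\circ$, which is the complement of a proper analytic subset. Let $\DD'=\DD^\circ\times_{S^\circ}S'$. A point $s\in\DD'$ above $\tau$ gives a one-cycle $Z_s=\sum n_j\mathcal{C}_{j,s}$ on $A_\tau$, and so a smooth $2$-cycle on $T$. For $\omega\in\bigwedge^3M_\C$, integration along the fibers gives a closed $1$-form on $\DD'$,
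\[
\beta(\omega)=\sum_jn_j\int_{\mathcal{C}_j/\DD'}\omega .
\]
The map $\beta$ is linear, compatible with complex conjugation, and $\Gamma$-equivariant. By the definition of curvature, with the appropriate orientation convention, the function $s\mapsto I_{Z_s}(u,v,w)$ satisfies
\begin{equation}\label{eq:variation}
dI_{Z_s}(u,v,w)=\beta(u\wedge v\wedge w).
\end{equation}

We study $\beta$ along polydiscs. The space $M_\R$ is the sum of $d$ eigenspaces for $F$, each of dimension $2n$. Assign $n$ of the indices $1,\dots,g$ to each eigenspace, once and for all. A \emph{frame} is a basis $\varphi=(x_a,y_a)_{1\leq a\leq g}$ of $M_\R$ such that $x_a$ and $y_a$ lie in the eigenspace assigned to $a$, and
\[
\theta=\sum_ay_a\wedge x_a.
\]
The group $G$ acts simply transitively on the set of frames. Write $P_a$ for the plane spanned by $x_a$ and $y_a$, and $\HH$ for the upper half-plane. A frame defines a holomorphic map
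\[
\HH^g\to\DD,\qquad z\mapsto\tau(\varphi,z),
\]
where $\Homology^{1,0}$ at the point $\tau(\varphi,z)$ is spanned by the vectors $\xi_a=z_ax_a+y_a$. We abbreviate $\tau(\varphi)=\tau(\varphi,(i,\dots,i))$. For the flat K\"ahler metric with K\"ahler form $\theta$ at $\tau(\varphi,z)$, the $1$-forms $x_a$ are orthogonal and
\begin{equation}\label{eq:norm}
\|x_a\|^2=1/\operatorname{Im}z_a.
\end{equation}

In the next two statements, $U\subset\HH^g$ is a product of discs together with a continuous lift $U\to\DD'$ of the map $z\mapsto\tau(\varphi,z)$. We write $\beta(\omega)|_U$ for the pullback to $U$.

\begin{lem}\label{local}
Let $a,b,c$ be distinct indices and let $\omega\in P_a\wedge P_b\wedge P_c$. Then $\beta(\omega)|_U$ is the differential of a function that depends only on $z_a,z_b,z_c$.
\end{lem}
\begin{proof}
Put $P=P_a\wedge P_b\wedge P_c$, a real vector space of dimension $8$. Choose a linear map $\Phi\colon P\to C^\infty(U,\R)$ with $d\Phi(\omega)=\beta(\omega)|_U$, and extend it $\C$-linearly. Consider the four vectors
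\begin{equation}\label{eq:four}
\xi_a\wedge\xi_b\wedge\xi_c,\qquad x_a\wedge\xi_b\wedge\xi_c,\qquad\xi_a\wedge x_b\wedge\xi_c,\qquad\xi_a\wedge\xi_b\wedge x_c
\end{equation}
of $P_\C$, which depend on $z$. Applying $\Phi$ to them and evaluating at the same point $z$, we get four functions $N,N_a,N_b,N_c$ on $U$. By the chain rule, at the point $z$ we have
\[
dN=N_a\,dz_a+N_b\,dz_b+N_c\,dz_c+\beta(\xi_a\wedge\xi_b\wedge\xi_c)_z .
\]

The last term is zero. Indeed, each constant form $\xi_a$ has type $(1,0)$ on the fiber over $\tau(\varphi,z)$ and vanishes on the holomorphic sections $\{t\}\times\DD$. So it has type $(1,0)$ on the total space, at the points of this fiber. A form of type $(3,0)$ vanishes when two of its arguments are tangent to a complex curve, and hence its integral along the fibers is zero.

It follows that $N$ is holomorphic and depends only on $z_a,z_b,z_c$. The same then holds for its partial derivatives $N_a,N_b,N_c$. The vectors \eqref{eq:four} span the part of $P_\C$ of types $(3,0)$ and $(2,1)$, so together with their conjugates they form a basis of $P_\C$. The coordinates of $\omega$ in this basis depend only on $z_a,z_b,z_c$. As $\Phi$ is real, $\Phi(\omega)$ is the corresponding combination of $N,N_a,N_b,N_c$ and their conjugates.
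\end{proof}

The following is the only place where the assumption on $g$ is used.

\begin{prop}\label{rigid}
Suppose that $g\geq4$. For every frame, every $U$, all distinct $a,b,c$ and every $\omega\in P_a\wedge P_b\wedge P_c$, we have $\beta(\omega)|_U=0$.
\end{prop}
\begin{proof}
Fix $a,b,c$ and a fourth index $r$. Identify the set of frames with $G$, and let $\Omega\subset G$ be the set of frames with $\tau(\varphi)\in\DD^\circ$. It is open, $\Gamma$-invariant and of full measure.

Let $\varphi\in\Omega$ and let $s\in\DD'$ lie above $\tau(\varphi)$. The point $s$ determines a lift of $z\mapsto\tau(\varphi,z)$ near $(i,\dots,i)$. The frame gives a basis of eight vectors $\omega$ of $P_a\wedge P_b\wedge P_c$. Evaluate the eight forms $\beta(\omega)$ at $(i,\dots,i)$ on the six real coordinate vectors belonging to $z_a,z_b,z_c$. This gives a vector $\nu(\varphi,s)\in\R^{48}$. Let $B(\varphi)$ be the unordered $k$-tuple of these vectors, as $s$ runs over the points above $\tau(\varphi)$. Then $B$ is a continuous $\Gamma$-invariant map from $\Omega$ to the $k$-th symmetric product of $\R^{48}$.

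Let $G_r\cong\SL_2(\R)$ be the group that changes the pair $(x_r,y_r)$ linearly and keeps the other vectors of a frame. It acts on $G$ by right multiplication by a closed noncompact subgroup. For $h\in G_r$, the maps $\tau(\varphi h,\cdot)$ and $\tau(\varphi,\cdot)$ differ only by a M\"obius transformation of $z_r$. By Lemma \ref{local}, the map $h\mapsto B(\varphi h)$ is therefore locally constant on the set $\{h\in G_r\mid\varphi h\in\Omega\}$. If $\varphi\in\Omega$, this set is the preimage of the complement of a closed discrete subset under a circle fibration $G_r\to\HH$, so it is connected. Hence $B(\varphi h)=B(\varphi)$ whenever both sides are defined. By Proposition \ref{moore}, the map $B$ is constant almost everywhere, and by continuity it is constant on $\Omega$. In particular, $\nu$ takes only finitely many values.

Now let $h\in\SO(2)$ rotate the pair $(x_a,y_a)$. We have $\tau(\varphi h)=\tau(\varphi)$, so $\nu(\varphi h,s)$ is defined for all $h$. It is continuous in $h$ and takes finitely many values, so it is constant. The rotation $h=-1$ does not change the map $\tau(\varphi,\cdot)$, and it changes the sign of each of the eight vectors $\omega$. Thus $\nu(\varphi,s)=-\nu(\varphi,s)$, that is, $\nu=0$.

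Every point of $U$ can be moved to $(i,\dots,i)$ by changing the frame inside the same planes $P_1,\dots,P_g$. So $\beta(\omega)|_U$ vanishes in the directions of $z_a,z_b,z_c$. It vanishes in the remaining directions by Lemma \ref{local}.
\end{proof}

\begin{prop}\label{vanishing}
Suppose that $g\geq4$. For every $s_0\in\DD'$ and every isotropic triple $(u,v,w)$, we have $I_{Z_{s_0}}(u,v,w)=0$.
\end{prop}
\begin{proof}
Let $\tau_0\in\DD^\circ$ be the image of $s_0$. The vectors $u,v,w$ lie in an $F$-subspace $L\subset M_\Q$ that is Lagrangian for $\psi$. Choose a basis $x_1,\dots,x_g$ of $L_\R$ that is orthonormal at $\tau_0$, with each $x_a$ in the eigenspace assigned to $a$. Let $y_a\in M_\R$ be the vector for which $ix_a+y_a$ has type $(1,0)$. Since $L_\R$ is Lagrangian, $\varphi=(x_a,y_a)$ is a frame, and $\tau(\varphi)=\tau_0$.

The set $V=\{z\in\HH^g\mid\tau(\varphi,z)\in\DD^\circ\}$ is the complement of a proper analytic subset, so it is connected and dense. Let $V'$ be the connected component of the covering space $V\times_{\DD^\circ}\DD'$ that contains the point given by $s_0$. It maps onto $V$. The vector $u\wedge v\wedge w$ is a linear combination of vectors $x_a\wedge x_b\wedge x_c$ with distinct indices. By Proposition \ref{rigid} and \eqref{eq:variation}, the function $I_{Z_s}(u,v,w)$ is constant on $V'$.

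Choose a sequence of points of $V'$ along which all the $\operatorname{Im}z_a$ tend to infinity. By \eqref{eq:norm}, the norms of $u,v,w$ tend to $0$, and so does the Lipschitz constant of the map $(u,v,w)\colon A_\tau\to(\R/\Z)^3$. The area of $Z_s$ in $A_\tau$ is $\sum|n_j|\deg_\theta\mathcal{C}_{j,s}$, because the curves are holomorphic, and this number is constant on $V'$. Hence the area of the image of $Z_s$ in $(\R/\Z)^3$ tends to $0$. By Lemma \ref{small_area}, the constant value of $I_{Z_s}(u,v,w)$ is $0$.
\end{proof}

What is left is linear algebra, and it is here that the arithmetic of $F$ enters.

\begin{lem}\label{algebra}
Let $I\colon M\times M\times M\to\R/\Z$ be a trilinear map that changes sign when two arguments are exchanged. Suppose that $I$ vanishes on all isotropic triples and that
\begin{equation}\label{eq:half}
I(u,u,w)=\tfrac12\Tr\psi(u,w)\pmod\Z\qquad\text{for all }u,w\in M.
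\end{equation}
Then $n\leq2$. If $n=2$, then $2$ splits completely in $F$.
\end{lem}
\begin{proof}
We regard a symmetric $n\times n$ matrix $X$ with entries in $\OO^\vee$ as an $\OO$-linear map $\bigoplus\OO p_i\to\bigoplus\OO^\vee q_i$. The form $\psi$ vanishes on its graph. So for $u_1,u_2,u_3\in\bigoplus\OO p_i$ we have
\[
I(u_1+Xu_1,\,u_2+Xu_2,\,u_3+Xu_3)=0.
\]
In the expansion of the left-hand side, the terms of degree $0$ and $3$ in $X$ are values of $I$ on isotropic triples, and the term of degree $1$ is additive in $X$. Subtracting the identities for $X$ and for $Y$ from the identity for $X+Y$, we obtain
\begin{equation}\label{eq:relation}
\sum_{\sigma\in\mathfrak{S}_3}\sgn(\sigma)\,I(u_{\sigma(1)},Xu_{\sigma(2)},Yu_{\sigma(3)})=0
\end{equation}
for all symmetric $X$ and $Y$. We write $E_{ij}$ for the elementary matrices.

Suppose first that $n\geq3$. Choose $b\in\OO^\vee$ with $\Tr b=1$ and put $q'_i=bq_i$. Take $(u_1,u_2,u_3)=(p_1,p_2,p_3)$. For $X=b(E_{12}+E_{21})$ and $Y=b(E_{13}+E_{31})$, relation \eqref{eq:relation} is
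\[
I(p_1,q'_1,q'_1)+I(p_2,q'_1,q'_2)-I(p_3,q'_1,q'_3)=0.
\]
For $X=bE_{11}$ and $Y=b(E_{23}+E_{32})$, it is
\[
-I(p_2,q'_1,q'_2)+I(p_3,q'_1,q'_3)=0.
\]
The sum of the two gives $I(p_1,q'_1,q'_1)=0$, whereas \eqref{eq:half} gives $\frac12$. Hence $n\leq2$.

Suppose now that $n=2$. For $a\in\OO$ and $b,c\in\OO^\vee$, put
\begin{align*}
K(a;b,c)&=I(ap_2,bq_2,cq_2),\\
J(b,c)&=I(p_1,bq_1,cq_2),\\
\Delta(b,c)&=K(1;b,c)+J(c,b)-J(b,c).
\end{align*}
Take $(u_1,u_2,u_3)=(ap_2,p_2,p_1)$, $X=bE_{22}$ and $Y=c(E_{12}+E_{21})$. As $Xp_1=0$, relation \eqref{eq:relation} has four terms:
\[
I(ap_2,bq_2,cq_2)-I(p_2,abq_2,cq_2)+I(p_1,abq_2,cq_1)-I(p_1,bq_2,acq_1)=0.
\]
In other words,
\begin{equation}\label{eq:K}
K(a;b,c)=K(1;ab,c)+J(c,ab)-J(ac,b).
\end{equation}
Setting $c=b$ and using \eqref{eq:half}, we get
\begin{equation}\label{eq:Delta}
\Delta(ab,b)=\tfrac12\Tr(ab)\pmod\Z.
\end{equation}
On the other hand, $K(a;b,c)+K(a;c,b)=0$. By \eqref{eq:K}, this means that
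\[
\Delta(ab,c)+\Delta(ac,b)=0.
\]
For $c=ab$ it reads $\Delta(ab,ab)+\Delta(a^2b,b)=0$. Formula \eqref{eq:Delta}, applied to the pairs $(1,ab)$ and $(a^2,b)$, now shows that $\Tr((a+a^2)b)$ is even. This holds for all $b\in\OO^\vee$, so $a+a^2\in2\OO$ for all $a\in\OO$. Every element of $\OO/2\OO$ is thus idempotent, and $\OO/2\OO\cong\mathbb{F}_2^d$.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $n=2$ and $2$ splits completely, then $2$ is mild, so the first part follows from Theorem \ref{thm:mild}.

For the second part, suppose that the set of points of $S$ at which some odd multiple of $\gamma$ is algebraic is not contained in a countable union of proper closed subvarieties. Pairs of effective one-cycles in the fibers of $\mathcal{A}\to S$ are parametrized by countably many varieties. So there are an odd integer $m$ and a variety, dominating $S$, that parametrizes differences of effective cycles with class $m\gamma$. Replace this variety by a subvariety that is dominant and generically finite over $S$, normalize the components of the universal cycle, and shrink $S$. By generic smoothness, we obtain a family of one-cycles with $[Z_s]=m\gamma$.

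Choose $s\in\DD'$ and put $I=I_{Z_s}$. By Proposition \ref{vanishing}, $I$ vanishes on isotropic triples. By Lemma \ref{volume} and \eqref{eq:gamma}, it satisfies the other hypotheses of Lemma \ref{algebra}, since $m$ is odd. As $n\geq2$, we conclude that $n=2$ and that $2$ splits completely in $F$.
\end{proof}

\section{Abelian fourfolds and fields of squarefree discriminant}

Let $F$ be real quadratic with $\OO=\Z[\alpha]$, and let $n=2$. To treat all degrees we need the integral Hodge classes of degree $4$.

\begin{prop}\label{degree_four}
For very general $A$, the integral Hodge classes in $\Homology^4(A,\Z)$ are generated by $\theta^2/2$, $\theta\,\theta_\alpha$ and $\theta_\alpha^2/2$.
\end{prop}
\begin{proof}
A rational class that is Hodge at a very general point is Hodge at every point of $\DD$. It is then fixed by the circle groups defining all the complex structures in $\DD$, and these generate $G=\Sp_4(\R)^2$. The invariants of $\Sp_4(\R)$ in $\bigwedge^*\R^4$ are generated by the symplectic form. Therefore the three classes span the rational Hodge classes of degree $4$. They are integral, and it remains to show that they span a saturated sublattice.

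Let $M_0=\OO p_1\oplus\OO p_2$. By \eqref{eq:lattice} we have $M=M_0\oplus M_0^*$, where the dual is taken over $\Z$. Up to a sign independent of $a\in\OO$, the class $\theta_a$ is multiplication by $a$ in $M_0\otimes M_0^*=\End(M_0)$. Likewise, $\theta_a^2/2$ is $\bigwedge^2a$ in the direct summand $\End(\bigwedge^2M_0)$ of $\bigwedge^4M$. Evaluate the three classes on $p_1\wedge p_2$. In the direct summand $\OO p_1\wedge\OO p_2\cong\OO\otimes_\Z\OO$ of $\bigwedge^2M_0$ we obtain, up to sign,
\[
1\otimes1,\qquad\alpha\otimes1+1\otimes\alpha,\qquad\alpha\otimes\alpha.
\]
These vectors are part of a basis of $\OO\otimes_\Z\OO$. So a rational combination of the three classes is integral only if its coefficients are integers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fourfolds}]
The prime $2$ splits in $F$ if and only if $D\equiv1\pmod8$. If it does not split, then $\gamma$ is not algebraic on a very general $A$, by Theorem \ref{thm:main}.

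Suppose that it splits. Then an odd multiple of $\gamma$ is algebraic, again by Theorem \ref{thm:main}. The class $2\gamma$ is algebraic on a general principally polarized abelian fourfold, which is a Prym variety (see also \cite[Corollary 1.2]{EFS}). By specialization it is algebraic on all of them. Hence $\gamma$ is algebraic. Proposition \ref{BF} gives the integral Hodge conjecture in degree $6$, and it shows that $\theta^2/2$ and $\theta_\alpha^2/2$ are algebraic. Degree $4$ now follows from Proposition \ref{degree_four}, and degree $2$ is the Lefschetz theorem on $(1,1)$-classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:squarefree}]
A discriminant is congruent to $0$ or $1$ modulo $4$, so a squarefree one is odd. Thus $2$ and $3$ are unramified in $F$. The $\ell$-adic valuation of the discriminant is at least $\sum_{\pp\mid\ell}f(\pp)(e(\pp)-1)$, so $e(\pp)\leq2$ for all $\pp$.

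If $n=1$, all primes are therefore mild. If $n=2$, all odd primes are mild, and $2$ is mild when it splits completely. In these cases Theorem \ref{thm:mild} applies. The case $g=3$ is \cite{Gra}. In every remaining case we have $n\geq2$ and $g\geq4$, and the second part of Theorem \ref{thm:main} shows that $\gamma$ is not algebraic.
\end{proof}

Theorem \ref{thm:mild} has no genericity assumption, so it also applies to abelian varieties with complex multiplication. For example, let $m>1$ be odd and squarefree, and let $(A,\theta)$ have an automorphism $\zeta$ whose characteristic polynomial on $\Homology^1(A,\Z)$ is the $m$-th cyclotomic polynomial. Then $A$ has real multiplication by the maximal order $\Z[\zeta+\zeta^{-1}]$, with $n=1$, and $e(\pp)\leq\ell-1$ for every $\pp$ above every $\ell$. So $A$ satisfies the integral Hodge conjecture for one-cycles, whatever its CM type.

\end{document}
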